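\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{condition}{Condition}[section]
\floatstyle{ruled}
\newfloat{protocol}{htb}{lop}
\floatname{protocol}{Protocol}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title{Simultaneous Communication Complexity of Submodular Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study combinatorial auctions without interaction: each player sends one message of polynomial length, and a referee allocates the $m$ items. Dobzinski, Nisan, and Oren asked how well such a protocol can approximate the optimal welfare when valuations are submodular, or even gross substitutes. We show that for both classes the best ratio is $m^{1/5}$, up to logarithmic factors. We give a randomized protocol with ratio $O(m^{1/5}\log m)$ for all submodular valuations, and we prove a lower bound of $\Omega(m^{1/5}/\log m)$ for randomized protocols that holds even for matroid rank valuations.
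\end{abstract}

\section{Introduction}\label{sec:intro}

A combinatorial auction divides $m$ items among $n$ players, each of whom has a private value for every bundle of items. The goal is to maximize the \emph{welfare}, which is the sum of the players' values for the bundles they receive. A valuation consists of $2^m$ numbers, so the players cannot simply report their preferences.

For the standard valuation classes, interaction overcomes this difficulty. If valuations are \emph{submodular}, meaning that marginal values decrease as a bundle grows, then handing out the items greedily gives half of the optimal welfare~\cite{LLN}. If they are \emph{gross substitutes}, then an optimal allocation can be found with polynomial communication~\cite{NS}. In both cases, what a player says depends on what the others have already said.

Dobzinski, Nisan, and Oren~\cite{DNO} asked whether this dependence is needed. In a \emph{simultaneous} protocol, every player sends a single message to a referee, who must then choose the allocation. They gave a simultaneous protocol with polynomial communication and approximation ratio $\tilde O(m^{1/3})$ for XOS valuations, a class that contains the submodular ones. They also showed that for XOS valuations, a ratio of $m^{1/4-\epsilon}$ is impossible.

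Their hard valuations are not submodular, and they left open what can be achieved for submodular or gross substitutes valuations. To our knowledge, no super-constant lower bound was known for either class.

\subsection{Our results}\label{sec:results}

We study the following question: ``If each player has a submodular valuation and sends one message of polynomial length, how much of the optimal welfare can the referee obtain?'' We answer it up to a factor of $O(\log^2 m)$. Table~\ref{tbl:results} summarizes the results.

\subsubsection{Submodular valuations}

We give a simultaneous protocol with ratio $O(m^{1/5}\log m)$ for any number of submodular players (Theorem~\ref{thm:upper}). Each player sends one value and $\tilde O(m^{8/5})$ further bits. The messages are deterministic, and only the referee uses randomness. By the lower bound of~\cite{DNO}, this ratio is unattainable for XOS valuations, so the two classes are separated by a polynomial factor.

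\subsubsection{Gross substitutes valuations}

The exponent $1/5$ is optimal. Every randomized simultaneous protocol with polynomial communication has ratio $\Omega(m^{1/5}/\log m)$, even when every valuation is the rank function of a matroid (Theorem~\ref{thm:lower}). For any constant $\epsilon>0$ and large $m$, a ratio of $m^{1/5-\epsilon}$ requires messages of more than $2^{m^\epsilon}$ bits.

Matroid rank functions are gross substitutes. Thus a class that can be solved exactly with interaction is, without interaction, essentially as hard as the class of all submodular valuations.

\renewcommand{\arraystretch}{1.4}
\begin{table}[htb]
\centering
\begin{tabular}{c|c|c}
 & upper bound & lower bound\\ \hline
submodular, earlier work & $\tilde O(m^{1/3})$ \cite{DNO} & a constant \cite{DV}\\ \hline
submodular & $O(m^{1/5}\log m)$ (Thm.~\ref{thm:upper}) & $\Omega(m^{1/5}/\log m)$ (Thm.~\ref{thm:lower})\\ \hline
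gross substitutes & $O(m^{1/5}\log m)$ (Thm.~\ref{thm:upper}) & $\Omega(m^{1/5}/\log m)$ (Thm.~\ref{thm:lower})
\end{tabular}
\caption{Approximation ratios of simultaneous protocols with polynomial communication.}
\label{tbl:results}
\end{table}
\renewcommand{\arraystretch}{1}

\subsection{Ideas behind our results}\label{sec:ideas}

Both bounds have points of contact with the work of Plaut and Roughgarden~\cite{PR} on the communication complexity of fair division. In this overview $\alpha\approx m^{1/5}$, and we ignore logarithmic factors.

\subsubsection{Weak bundles}

The approximation scheme for envy-freeness in~\cite[Section 4]{PR} rests on a dichotomy: either a simple division works, or the player can describe the relevant part of her valuation in few bits. The description is short because of a count of overlapping bundles. If there were too many overlaps, some bundle would contain many items of large marginal value, and adding these one at a time would make the bundle worth more than it is.

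We use a similar count for a different family of bundles. The simple division is now to give a player a random sample of the available items. This works unless much of the sampling probability lies in a \emph{weak} bundle, one whose small subsets all have low value. A player may have exponentially many weak bundles, so she sends a short representative list. If a weak bundle overlaps many listed bundles lightly, then the count shows that few of its items keep a large marginal value once samples from the list have been added.

This gives the referee a dichotomy of its own. For each player, it can either find a small sample of high expected value, or find a short list of items that contains most of what that player could usefully receive. If the samples give little welfare, then the lists are short, and a lottery among the players who list each item gives high welfare.

\subsubsection{Hiding one item in a large set}

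The hard submodular valuations of~\cite[Section 6]{PR} grow steeply until bundles reach a certain size, and are constant beyond it. Private bits are stored as dips of depth one on the bundles of exactly that size. We let the dips continue above this layer: a bundle loses one unit for each hidden set that contains it. The result is a valuation of very small total value on $2\alpha$ items, which we call a \emph{cell}. It conceals one special item in each of a huge number of sets of size $\alpha$.

We then join $\alpha^3$ cells using the matroid construction of Balcan and Harvey~\cite{BH}. This gives a matroid on $\alpha^4$ items with a huge number of sets of size $\alpha^2$. Each of these sets has $\alpha$ special items that carry nearly all of its value. Finally, we arrange the players so that only one set matters for each player, and she cannot tell which. This step costs one more factor of $\alpha$, for a total of $\alpha^5$ items.

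\subsection{Related work}

Nisan and Segal~\cite{NS} began the systematic study of communication in combinatorial auctions. For submodular valuations, Dobzinski and Vondr\'ak~\cite{DV} proved a constant lower bound on the ratio that holds even with unlimited interaction.

The paper closest to ours is~\cite{DNO}. We borrow from it the use of maximal families of disjoint bundles in protocols, and the use of a shared ``center'' and hidden ``petals'' in lower bounds. Alon et al.~\cite{ANRW} and Assadi~\cite{Assadi} proved lower bounds for several rounds. The first of these concerns unit-demand players with very short messages, and the second concerns XOS players. Braverman, Mao, and Weinberg~\cite{BMW} studied simultaneous protocols for two XOS players.

One way to build a simultaneous protocol is for each player to send a \emph{sketch} that approximates her value for every bundle~\cite{GHIM,BDFKNR,CD}. Coverage valuations have arbitrarily accurate sketches of polynomial size~\cite{BDFKNR,CGKPTT}, so they are easy in our model. For matroid rank functions, however, sketches must lose a factor of $\tilde\Omega(m^{1/3})$~\cite{BH}. This does not by itself give a lower bound for auctions, because the referee can allocate well without knowing the values of most bundles. Indeed, our protocol beats that bound.

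Two further tools come from elsewhere. Our representative list is chosen by proportional approval voting, and we analyze it with the standard exchange argument (see~\cite{AEHLSS}). Our sampling lemma is in the spirit of the sample-and-prune method of Kumar et al.~\cite{KMVV}.

Section~\ref{sec:model} defines the model, and Section~\ref{sec:upper} gives the protocol. Section~\ref{sec:approach} reduces the lower bound to the construction of matroids satisfying two conditions. Section~\ref{sec:lower} constructs these matroids.

\section{Model}\label{sec:model}

\subsection{Combinatorial auctions}

We write $[k]=\{1,\dots,k\}$, and logarithms are in base 2. The players are $[n]$, and $M$ is a set of $m\ge2$ items. Player $i$ has a valuation $v_i:2^M\to\mathbb{R}_{\ge0}$ that is monotone and satisfies $v_i(\emptyset)=0$. An \emph{allocation} is a tuple $(S_1,\dots,S_n)$ of disjoint bundles, and its welfare is $\sum_i v_i(S_i)$. The maximum welfare is $\OPT$. By monotonicity, it makes no difference whether all items must be allocated.

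Let $v(g\mid U)=v(U\cup\{g\})-v(U)$. The valuation $v$ is \emph{submodular} if $v(g\mid U)\ge v(g\mid U')$ whenever $U\subseteq U'$. A submodular valuation is subadditive, and for all bundles $X$ and $U$ it satisfies
\begin{equation}\label{eq:marginals}
v(X)\le v(U)+\sum_{g\in X}v(g\mid U).
\end{equation}
Matroid rank functions are gross substitutes~\cite{Murota}, and gross substitutes valuations are submodular~\cite{GS}. These inclusions are all that we need to know about gross substitutes.

\subsection{Communication complexity}

In a \emph{simultaneous protocol}, each player sends one message, which depends only on her own valuation and on public random bits. The referee computes an allocation from the messages and the random bits. The \emph{communication cost} is the length of the longest message. A protocol has \emph{ratio} $\rho$ on a class of valuations if its expected welfare is at least $\OPT/\rho$ on every input from that class.

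We do not restrict computation or consider incentives. As in~\cite{PR}, $v^{size}$ is the number of bits needed to write down one value, and we assume that it is polynomial in $m$.

\section{An upper bound for submodular valuations}\label{sec:upper}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:upper}
For any number of players with submodular valuations, Protocol~\ref{pro:main} has ratio $O(m^{1/5}\log m)$ and communication cost $O(m^{8/5}\log^2 m)+v^{size}$.
\end{theorem}

Throughout the section, $\alpha=\lceil m^{1/5}\rceil+4$. Thus $\alpha\ge5$ and $m\le\alpha^5$. Sections~\ref{sec:weak} and~\ref{sec:summary} concern a single submodular valuation $v$. The protocol will apply them to rescaled versions of each $v_i$.

\subsection{Strong and weak bundles}\label{sec:weak}

\begin{definition}
A bundle $T$ is \emph{strong} if $v(X)\ge|X|$ for all $X\subseteq T$. For an integer $\tau\ge1$, a bundle $S$ is \emph{$\tau$-weak} if $v(X)\le2\tau$ for all $X\subseteq S$ with $|X|\le\alpha\tau$.
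\end{definition}

Both properties are inherited by subsets. The first lemma resembles the counting step of~\cite{PR}.

\begin{lemma}\label{lem:count}
Let $S$ be $\tau$-weak.
\begin{enumerate}
\item[(a)] Suppose that $g_1,\dots,g_r\in S$, and that for each $t$ there is a bundle $U\supseteq\{g_1,\dots,g_{t-1}\}$ with $v(g_t\mid U)\ge1/2$. Then $r\le4\tau$.
\item[(b)] Every strong bundle has at most $2\tau$ items in $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), submodularity gives $v(g_t\mid\{g_1,\dots,g_{t-1}\})\ge1/2$ for each $t$. If $r>4\tau$, then the first $4\tau+1\le\alpha\tau$ items have value more than $2\tau$, which is a contradiction. In (b), any $2\tau+1$ items of a strong bundle have value more than $2\tau$, so they cannot all lie in $S$.
\end{proof}

Weak bundles are the only obstacle to sampling. Call a probability distribution on items \emph{$\tau$-spread} if it gives probability at most $1/2$ to every $\tau$-weak bundle.

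\begin{lemma}\label{lem:sample}
Let $Y$ be the set of items obtained in $\alpha\tau$ independent draws from a $\tau$-spread distribution. Then $\E[v(Y)]\ge\tau/3$.
\end{lemma}

\begin{proof}
Suppose that the set $Y'$ of items drawn so far has $v(Y')\le\tau$. By~\eqref{eq:marginals}, the bundle $\{g: v(g\mid Y')\le1/\alpha\}$ is $\tau$-weak. The next draw falls outside it with probability at least $1/2$, and so adds at least $1/(2\alpha)$ to the value in expectation.

Let $p=\Pr[v(Y)>\tau]$. Before each draw, we have $v(Y')\le\tau$ with probability at least $1-p$. Hence $\E[v(Y)]\ge(1-p)\tau/2$. We also have $\E[v(Y)]\ge p\tau$, and one of these two bounds is at least $\tau/3$.
\end{proof}

\subsection{Summarizing a valuation}\label{sec:summary}

Fix $\tau$ and a nonempty set $G$ of items, and let $N=|G|$. We first choose a list of bundles to represent all of the weak bundles in $G$. Given a list $A_1,\dots,A_N$, let $c_g$ be the number of indices $j$ with $g\in A_j$. For $g\in G$ and $S\subseteq G$, define
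\[
w_g=\frac1{c_g+1}\qquad\text{and}\qquad w(S)=\sum_{g\in S}w_g .
\]

\begin{lemma}\label{lem:list}
There are $\tau$-weak bundles $A_1,\dots,A_N\subseteq G$, not necessarily distinct, such that every $\tau$-weak $S\subseteq G$ satisfies
\[
w(S)<1\qquad\text{and}\qquad\sum_{j=1}^N w(S\cap A_j)\ge\frac{|S|}2 .
\]
\end{lemma}

\begin{proof}
Among all lists of $N$ $\tau$-weak subsets of $G$, choose one that maximizes
\[
\Phi=\sum_{g\in G}\Big(1+\frac12+\dots+\frac1{c_g}\Big),
\]
where an item with $c_g=0$ contributes zero. Appending a $\tau$-weak bundle $S$ increases $\Phi$ by $w(S)$. Let $c'_g$ be the counts in the longer list. Deleting a bundle $A$ from that list decreases $\Phi$ by $\sum_{g\in A}1/c'_g$. These $N+1$ possible decreases sum to at most $N$, so one of them is less than 1. Maximality gives $w(S)<1$.

In particular, $c_g\ge1$ for all $g\in S$. Therefore $\sum_j w(S\cap A_j)=\sum_{g\in S}c_g/(c_g+1)\ge|S|/2$.
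\end{proof}

Fix such a list. The next lemma is the main step of the upper bound. We take a random bundle of low value, and discard the items that usually add little to it. Strong bundles mostly survive this. A large weak bundle that overlaps each $A_j$ lightly cannot survive, because its overlaps would supply more items of large marginal value than Lemma~\ref{lem:count} allows.

\begin{lemma}\label{lem:discard}
There is a set $B\subseteq G$ with the following properties.
\begin{enumerate}
\item[(a)] Every strong bundle has at most $8\alpha\tau$ items in $B$.
\item[(b)] If $S\subseteq G\setminus B$ is $\tau$-weak and $w(S\cap A_j)\le2/\alpha$ for all $j$, then $|S|\le48\tau N/\alpha^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define a random bundle $Z$ as follows. Choose $j\in[N]$ uniformly, and make $\alpha$ independent draws. Each draw returns the item $g\in A_j$ with probability $w_g$, and returns nothing with probability $1-w(A_j)$. Let $Z$ be the set of items returned. Since $A_j$ is $\tau$-weak, $v(Z)\le2\tau$.

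Let $Z_1,\dots,Z_\alpha$ be independent copies of $Z$, and let $U_t=Z_1\cup\dots\cup Z_t$, with $U_0=\emptyset$. Then $v(U_\alpha)\le2\alpha\tau$. Define
\[
B=\big\{g\in G:\ \Pr[\,v(g\mid U_\alpha)<1/2\,]\ge1/2\big\}.
\]

For (a), let $T$ be strong, and let $T'=\{g\in T: v(g\mid U_\alpha)<1/2\}$. By~\eqref{eq:marginals}, we have $|T'|\le v(T')\le2\alpha\tau+|T'|/2$, so $|T'|\le4\alpha\tau$ always. Since $\E|T'|\ge|T\cap B|/2$, the claim follows.

For (b), let $S_t=\{g\in S: v(g\mid U_t)\ge1/2\}$. Submodularity gives $S_t\supseteq S_\alpha$ for $t\le\alpha$. Since $S$ is disjoint from $B$, we get $\E|S_t|\ge|S|/2$. For $0\le t<\alpha$, call step $t$ a \emph{hit} if $Z_{t+1}$ intersects $S_t$. Choosing one item of $Z_{t+1}\cap S_t$ at each hit gives a sequence as in Lemma~\ref{lem:count}(a). Hence there are never more than $4\tau$ hits.

Now condition on $U_t$ and on the index $j$ used for $Z_{t+1}$, and let $x=w(S_t\cap A_j)\le2/\alpha$. The probability of a hit is
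\[
1-(1-x)^\alpha\ \ge\ 1-e^{-\alpha x}\ \ge\ \frac{\alpha x}{1+\alpha x}\ \ge\ \frac{\alpha x}3 .
\]
Averaging over $j$ and applying Lemma~\ref{lem:list} to $S_t$, the probability of a hit given $U_t$ is at least $\alpha|S_t|/(6N)$. Summing over the $\alpha$ steps gives $4\tau\ge\alpha^2|S|/(12N)$, as required.
\end{proof}

We can now prove the referee's dichotomy. The set $P$ below is chosen after the player has sent her message.

\begin{lemma}\label{lem:dichotomy}
Given $G$, the list $A_1,\dots,A_N$, the set $B$, and any $P\subseteq G$, one can compute one of the following without further knowledge of $v$:
\begin{enumerate}
\item[(i)] a $\tau$-spread distribution on $P$;
\item[(ii)] a set $Q\subseteq P$ with $|Q|\le96\tau N/\alpha^2$, such that every strong bundle has at most $10\alpha\tau$ items in $P\setminus Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w(P)\ge2$, return the distribution on $P$ that is proportional to $w$. It is $\tau$-spread by Lemma~\ref{lem:list}.

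Otherwise, start with $R=P$. While some $j$ has $w(R\cap A_j)>2/\alpha$, remove the items of $A_j$ from $R$. This happens fewer than $\alpha$ times. Let $Q=R\setminus B$. By Lemma~\ref{lem:discard}(b), every $\tau$-weak subset of $Q$ has at most $48\tau N/\alpha^2$ items. So if $|Q|>96\tau N/\alpha^2$, the uniform distribution on $Q$ is $\tau$-spread, and we return it.

If not, we return $Q$. The set $P\setminus Q$ is covered by $B$ and fewer than $\alpha$ weak bundles. By Lemmas~\ref{lem:count}(b) and~\ref{lem:discard}(a), a strong bundle has at most $2\alpha\tau+8\alpha\tau$ items in it.
\end{proof}

It remains to choose $G$, which we want to be small. For each $r\ge1$, fix an inclusion-maximal family $\F_r$ of disjoint strong bundles of size $r$. Let $k\ge0$ be the least integer such that $\F_{k+1}$ covers at most $2m/\alpha$ items. It exists because $\F_{m+1}$ is empty. Let $G$ be the union of $\F_{k+1}$. This choice has three properties.
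\begin{enumerate}
\item[(G1)] $|G|\le2m/\alpha\le2\alpha^4$, and every item of $G$ has value at least 1.
\item[(G2)] Every strong bundle has at most $k$ items outside $G$, by the maximality of $\F_{k+1}$.
\item[(G3)] If $k\ge1$, then $\F_k$ covers more than $2m/\alpha$ items.
\end{enumerate}
The \emph{summary} of $v$ consists of $k$, $G$, and the family $\F_k$ if $k\ge1$. If $G\ne\emptyset$, it also contains the list $A_1,\dots,A_N$ and the set $B$ for each power of two $\tau$ with $1\le\tau<m$.

\subsection{The protocol}

The protocol picks a unit of value $\theta$ and builds three separate allocations. The first serves players who have many disjoint strong bundles. The second and third correspond to the two outcomes of Lemma~\ref{lem:dichotomy}. The referee cannot tell which allocation is best, so it chooses one at random.

Let $V_i=\max_g v_i(\{g\})$ and $V=\max_iV_i$. We assume that $V>0$, since otherwise $\OPT=0$. Let $\Theta$ be the set of numbers $2^z$, $z\in\mathbb Z$, in the interval $(V/(4m),V]$. Then $|\Theta|\le\log m+3$.

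\begin{protocol}
\begin{center}
Private inputs: $v_1,\dots,v_n$\\
Public inputs: $M$, $\alpha$
\end{center}
\begin{enumerate}
\item Each player $i$ sends $V_i$. For every $\theta=2^z$ in $(V_i/(4m),V_i]$, she sends the summary of $v_i/\theta$.

\item The referee chooses $\theta\in\Theta$ uniformly. Let $k_i$ and $G_i$ be as in the summary of $v_i/\theta$.

\item \emph{First allocation.} Consider the players with $k_i\ge1$ in order. Among the bundles in player $i$'s family $\F_{k_i}$, find one with the most unallocated items, and give her those items.

\item \emph{Second allocation.} Start again with all items, and consider all players in order. Let $P_i=G_i\setminus(Y_1\cup\dots\cup Y_{i-1})$. If $P_i=\emptyset$, set $\tau_i=0$ and $Q_i=Y_i=\emptyset$. Otherwise:
\begin{enumerate}
\item Try $\tau=1,2,4,\dots$ in turn. If $\tau\ge m$, stop with $Q_i=P_i$. If not, apply Lemma~\ref{lem:dichotomy} to $P_i$, and stop if it returns a set, which we call $Q_i$. Let $\tau_i$ be the final value of $\tau$.
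\item If $\tau_i=1$, let $Y_i$ be a single item of $P_i$. Otherwise, let $Y_i$ be the set of items obtained in $\alpha\tau_i/2$ independent draws from the distribution returned for $\tau_i/2$.
\end{enumerate}
Player $i$ receives $Y_i$.

\item \emph{Third allocation.} Start again with all items. Give each item $g\in\bigcup_iQ_i$ to a uniformly random player $i$ with $g\in Q_i$.

\item Output one of the three allocations, chosen uniformly.
\end{enumerate}
\caption{Simultaneous protocol for players with submodular valuations.}
\label{pro:main}
\end{protocol}

The referee has every summary that it needs in step 2. If $\theta\le V_i$, then player $i$ sent it, because $\theta>V/(4m)\ge V_i/(4m)$. If $\theta>V_i$, then $v_i/\theta$ has no nonempty strong bundle, so $k_i=0$ and $G_i=\emptyset$.

\subsection{Correctness}

We first analyze a fixed choice of $\theta$.

\begin{lemma}\label{lem:fixed}
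Let $T_1,\dots,T_n$ be disjoint bundles such that $T_i$ is strong for $v_i/\theta$. Conditioned on the choice of $\theta$, the expected welfare of Protocol~\ref{pro:main} is at least $\theta\sum_i|T_i|/(306\alpha)$.
\end{lemma}

\begin{proof}
Rescale so that $\theta=1$. Let $W_1,W_2,W_3$ be the welfare of the three allocations, and let
\[
x=\sum_i|T_i|,\qquad \kappa=\sum_ik_i,\qquad \sigma=\sum_i\tau_i .
\]

In the first allocation, every player receives a strong bundle, so $W_1$ is at least the number of allocated items. Suppose that this number is at most $m/\alpha$. By (G3), when player $i$ is considered, more than half of the items covered by her family are unallocated. She therefore receives at least $k_i/2$ items, and $W_1\ge\kappa/2$. In either case,
\begin{equation}\label{eq:first}
\alpha W_1\ge\min(m,\kappa).
\end{equation}

In the second allocation, $\tau_i$ is determined by $Y_1,\dots,Y_{i-1}$. Given these sets, the expected value of $Y_i$ is at least $\tau_i/6$. This follows from (G1) if $\tau_i=1$, and from Lemma~\ref{lem:sample} if $\tau_i\ge2$. Therefore
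\begin{equation}\label{eq:second}
\E[W_2]\ge\E[\sigma]/6 .
\end{equation}

Now fix the outcome of step 4. By Lemma~\ref{lem:dichotomy} and (G1), every player has
\[
|Y_i|\le\alpha\tau_i/2,\qquad |Q_i|\le192\alpha^2\tau_i,\qquad |T_i\cap(P_i\setminus Q_i)|\le10\alpha\tau_i .
\]
These bounds also hold when $\tau_i=0$ or $\tau_i\ge m$. Let $C=\bigcup_i(T_i\cap Q_i)$. An item of $T_i\setminus Q_i$ lies outside $G_i$, or in some $Y_j$, or in $P_i\setminus Q_i$. Using (G2) and the disjointness of the $T_i$, we get
\begin{equation}\label{eq:cover}
x\le|C|+\kappa+11\alpha\sigma .
\end{equation}

For $g\in C$, let $n_g$ be the number of sets $Q_i$ that contain $g$. Then $\sum_{g\in C}n_g\le192\alpha^2\sigma$. In the third allocation, an item $g\in T_i\cap Q_i$ goes to player $i$ with probability $1/n_g$. Her value is at least the number of items of $T_i$ that she receives. We apply the inequality $1/y\ge2/a-y/a^2$, valid for all $y,a>0$, with $a=16\alpha$:
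\begin{equation}\label{eq:third}
\E[W_3\mid\text{step 4}]\ \ge\ \sum_{g\in C}\frac1{n_g}\ \ge\ \frac{|C|}{8\alpha}-\frac{3\sigma}4 .
\end{equation}

Combining \eqref{eq:cover} with \eqref{eq:third} and taking expectations gives $x\le\kappa+8\alpha\,\E[W_3]+17\alpha\,\E[\sigma]$. Since $x\le m$, we may replace $\kappa$ by $\min(m,\kappa)$ in this inequality. Then \eqref{eq:first} and \eqref{eq:second} give
\[
x\le\alpha W_1+102\alpha\,\E[W_2]+8\alpha\,\E[W_3].
\]
The expected welfare of the output is $(W_1+\E[W_2]+\E[W_3])/3$, which is at least $x/(306\alpha)$.
\end{proof}

To find the bundles $T_i$, we use the marginal values along a fixed ordering as an additive underestimate of the valuation, as in~\cite[Section 3]{PR}.

\begin{lemma}\label{lem:ratio}
Protocol~\ref{pro:main} has ratio at most $1224\,\alpha(\log m+3)$.
\end{lemma}

\begin{proof}
Fix an optimal allocation $(O_1,\dots,O_n)$ and an ordering of $M$. For $g\in O_i$, let $\delta_g$ be player $i$'s marginal value for $g$ given the earlier items of $O_i$. Then $\delta_g\le V$ and $\sum_g\delta_g=\OPT\ge V$. By submodularity, $v_i(X)\ge\sum_{g\in X}\delta_g$ for all $X\subseteq O_i$. Hence
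\[
T_i^\theta=\{g\in O_i:\theta\le\delta_g<2\theta\}
\]
is strong for $v_i/\theta$.

The items with $\delta_g<V/(2m)$ contribute at most $\OPT/2$ in total. Every other item of $O_i$ lies in $T_i^\theta$ for some $\theta\in\Theta$. Therefore $\sum_{\theta\in\Theta}\theta\sum_i|T_i^\theta|\ge\OPT/4$. The claim follows by averaging Lemma~\ref{lem:fixed} over $\theta$.
\end{proof}

\subsection{Communication cost}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The ratio follows from Lemma~\ref{lem:ratio}, so we only need to bound the length of a message. The integer $k$, the set $G$, and the disjoint family $\F_k$ take $O(m\log m)$ bits. For each of $O(\log m)$ values of $\tau$, a summary also contains $N+1$ subsets of $G$, where $N\le2m^{4/5}$ by (G1). Thus a summary takes $O(m^{8/5}\log m)$ bits. Each player sends $O(\log m)$ summaries and one value.
\end{proof}

\section{Lower bound approach}\label{sec:approach}

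In our hard instances, teams of $\alpha$ players compete for sets of items called petals. Each player needs only a $1/\alpha$ fraction of her team's petal, and the referee must find out which items these are. The player could say so if she knew where the petal was. However, her valuation contains many sets that look just like it, and she cannot describe them all. In this section we isolate what this argument requires of the valuations.

From now on $\alpha\ge2$ is a free integer parameter. Let $b$ and $J$ be positive integers, and let $k=\alpha b$. Let $E$ be a set of $N$ elements, where $k$ divides $N$. Let $P_1,\dots,P_J\subseteq E$, and suppose that each $P_j$ is partitioned into $k$ \emph{blocks} of $\alpha$ elements. A \emph{marking} is a tuple $(T_1,\dots,T_J)$ in which $T_j$ consists of one element from each block of $P_j$. We will need a matroid on $E$ whose rank function $f$ satisfies two conditions.

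\begin{condition}\label{cond:low}
For all $j$, $f(P_j\setminus T_j)\le b$.
\end{condition}

\begin{condition}\label{cond:high}
For all $j$, $T_j$ is independent.
\end{condition}

\begin{lemma}\label{lem:reduction}
Suppose that for every marking there is a matroid satisfying Conditions~\ref{cond:low} and~\ref{cond:high}. Let $m\ge(\alpha+1)N$ and $n\ge\alpha N/k$. Then every simultaneous protocol with communication cost $\ell\le J/\alpha^2$ has ratio at least $\alpha/8$ on matroid rank valuations.
\end{lemma}

\begin{proof}
We define a distribution on inputs. There are $N/k$ teams of $\alpha$ players each. Any remaining players have the zero valuation, and we ignore them. Choose disjoint subsets of $M$ as follows: a \emph{center} of $N-\alpha k$ items, and for each team a \emph{petal} made of $k$ blocks of $\alpha$ items. The petals contain $\alpha N$ items in total. Number the blocks of every petal and every $P_j$, and number the members of each block.

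For each player $i$ and index $j$, fix an injection $\iota_{ij}:E\to M$. It maps $P_j$ onto the petal of $i$'s team, respecting the numbering, and maps $E\setminus P_j$ onto the center. Now make the following choices uniformly and independently:
\begin{itemize}
\item a permutation $\pi$ of $M$, which renames the items;
\item an index $j_i\in[J]$ for each player $i$;
\item a vector $X_{ij}\in[\alpha]^k$ for each player $i$ and index $j$.
\end{itemize}
The vector $X_{ij}$ selects one element from each block of $P_j$, so $X_i=(X_{i1},\dots,X_{iJ})$ specifies a marking. Let $f_i$ be the rank function of a fixed matroid for this marking. Let $\phi_i=\pi\circ\iota_{ij_i}$, and define
\[
v_i(S)=f_i(\phi_i^{-1}(S)).
\]
This is a matroid rank function on $M$. In what follows, the center and the petals refer to their images under $\pi$. Player $i$'s \emph{special} items are the images under $\phi_i$ of the $k$ elements selected by $X_{ij_i}$.

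A petal item is special for each player of its team independently with probability $1/\alpha$. It is therefore special for some player with probability at least $1-1/e\ge1/2$. Give each such item to one such player. By Condition~\ref{cond:high}, this shows that
\begin{equation}\label{eq:opt}
\E[\OPT]\ge\alpha N/2 .
\end{equation}

Next, fix the random bits of the protocol, and assume that all messages have exactly $\ell$ bits. Player $i$'s message $\mu_i$ is a function of $(\phi_i,X_i)$. Let $\mu=(\mu_1,\dots,\mu_n)$ and $\Pi=(\pi,j_1,\dots,j_n)$. For every value of $j_i$, the map $\phi_i$ is a uniformly random injection. Hence $j_i$ is independent of $(\phi_i,X_i)$. Writing $I$ for mutual information, we have
\[
I(X_{ij_i};\,\Pi,\mu)
=I(X_{ij_i};\,\mu_i\mid\Pi)
=I(X_{ij_i};\,\mu_i\mid\phi_i,j_i)
=\frac1J\sum_{j=1}^JI(X_{ij};\,\mu_i\mid\phi_i)
\le\frac\ell J .
\]
The first equality holds because $X_{ij_i}$ is independent of $\Pi$, and the players' inputs are independent given $\Pi$. The second holds because the distribution of $(X_i,\mu_i)$ given $\Pi$ depends only on $\phi_i$. The third uses the independence of $j_i$. The inequality holds because $X_{i1},\dots,X_{iJ}$ are independent given $\phi_i$, so the sum is at most $I(X_i;\mu_i\mid\phi_i)\le\ell$.

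Since $\ell/J\le1/\alpha^2$, Pinsker's inequality shows that $(X_{ij_i},\Pi,\mu)$ is within total variation distance $1/\alpha$ of the distribution in which $X_{ij_i}$ is replaced by an independent uniform vector. Let $S_i$ be the bundle that player $i$ receives. Let $p_i$ be the number of items of her team's petal in $S_i$, and let $s_i\le k$ be the number of her special items in $S_i$. Both $S_i$ and $p_i$ are functions of $(\Pi,\mu)$. If $X_{ij_i}$ were independent of $(\Pi,\mu)$, then $s_i$ would have expectation $\E[p_i]/\alpha$. Therefore
\[
\E[s_i]\le\frac{\E[p_i]}\alpha+\frac k\alpha .
\]
We have $\sum_ip_i\le\alpha N$, and there are $\alpha N/k$ players, so $\sum_i\E[s_i]\le2N$.

By Condition~\ref{cond:low} and subadditivity, $v_i(S_i)$ is at most $b+s_i$ plus the number of center items in $S_i$. The expected welfare is thus at most
\[
\frac{\alpha N}k\cdot b+2N+N=4N .
\]
This holds for every choice of the protocol's random bits. Together with~\eqref{eq:opt}, it shows that the ratio is at least $\alpha/8$.
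\end{proof}

\section{Simultaneous auctions are hard for gross substitutes}\label{sec:lower}

We now construct the matroids required by Lemma~\ref{lem:reduction}, with $N$ close to $\alpha^4$. This will show that the exponent in Theorem~\ref{thm:upper} cannot be improved.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that the following holds for all $m\ge2$, $n\ge m$, and $\ell\ge m$. Every randomized simultaneous protocol with communication cost $\ell$ has ratio at least
\[
c\left(\frac m{\log^2m\,\log^3\ell}\right)^{1/5}
\]
on matroid rank valuations. In particular, if $n=m$ and $\ell$ is polynomial in $m$, then the ratio is $\Omega(m^{1/5}/\log m)$.
\end{theorem}

Let $\alpha,K\ge2$ be integers, and let $D\ge2\log\alpha$ be an integer. We will choose them at the end. Set
\[
J=2^K,\qquad L=4K,\qquad b=4DLK,\qquad k=\alpha b,\qquad q=48\alpha k/K .
\]
All of these are integers.

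\subsection{A single cell}

We begin with our extension of the valuations in~\cite[Section 6]{PR}. As in that construction, the steep growth below a fixed bundle size absorbs the irregularities at that size.

\begin{lemma}\label{lem:cell}
Let $(H_j)$ be an indexed family of subsets of a finite set, and let $h(X)$ be the number of indices $j$ with $X\subseteq H_j$. Suppose that $h(X)\le D$ whenever $|X|\ge L$. Define
\[
u(X)=\begin{cases}2D|X|&\text{if }|X|<L,\\ 2DL-h(X)&\text{if }|X|\ge L.\end{cases}
\]
Then $u$ is a submodular valuation with integer values at most $2DL$. Moreover, if $g\notin H_j$, then $u(g\mid H_j)\ge1$ and $u(g\mid\emptyset)\ge1$.
\end{lemma}

\begin{proof}
For $g\notin X$, we have
\[
u(g\mid X)=\begin{cases}
2D&\text{if }|X|<L-1,\\
2D-h(X\cup\{g\})&\text{if }|X|=L-1,\\
\big|\{j:X\subseteq H_j,\ g\notin H_j\}\big|&\text{if }|X|\ge L.
\end{cases}
\]
The second expression lies in $[D,2D]$. The third lies in $[0,D]$ and does not increase as $X$ grows. Hence marginal values are nonnegative and non-increasing. The first two expressions are at least 1, and so is the third when $X=H_j$ and $g\notin H_j$.
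\end{proof}

A \emph{cell} is a copy of the set $[\alpha]\times\{0,1\}$. The next lemma provides many large subsets of a cell to which Lemma~\ref{lem:cell} applies.

\begin{lemma}\label{lem:code}
There are sets $C_1,\dots,C_J\subseteq[\alpha]\times\{0,1\}$, each of size $\alpha$, such that every set of $L$ elements is contained in $C_j$ for at most $D$ indices $j$.
\end{lemma}

\begin{proof}
Let each $C_j$ be the graph of an independent, uniformly random function from $[\alpha]$ to $\{0,1\}$. A given $D+1$ of these functions all agree at a given point with probability $2^{-D}$. They agree at $L$ or more points with probability at most $\alpha^L2^{-DL}\le2^{-DL/2}=2^{-2KD}$. There are fewer than $J^{D+1}\le2^{2KD}$ sets of $D+1$ indices, so the claim follows from a union bound.
\end{proof}

\subsection{Joining the cells}

Let $E$ be the union of $kq$ disjoint cells, arranged in $k$ rows of $q$ cells. Then
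\begin{equation}\label{eq:size}
N=|E|=2\alpha kq\le2^{15}\alpha^4D^2K^3 .
\end{equation}
Each index $j\in[J]$ will \emph{use} one cell in each row. For $I\subseteq[J]$, let $\col(I)$ be $k|I|$ minus the number of distinct cells used by members of $I$. This counts the collisions among the indices in $I$.

\begin{lemma}\label{lem:expand}
The cells used by each index can be chosen so that $\col(I)\le K|I|$ whenever $|I|\le4\alpha$.
\end{lemma}

\begin{proof}
Make all choices uniformly and independently. Fix $I$ with $|I|=r$, where $1\le r\le4\alpha$, and reveal its $kr$ choices one at a time. Whatever has been revealed, the next choice repeats an earlier cell with probability at most $4\alpha/q$. Hence
\[
\Pr[\col(I)\ge Kr]\le\binom{kr}{Kr}\Big(\frac{4\alpha}q\Big)^{Kr}\le\Big(\frac{4e\alpha k}{Kq}\Big)^{Kr}=\Big(\frac e{12}\Big)^{Kr}\le4^{-Kr}.
\]
There are at most $2^{Kr}$ sets of size $r$, and $\sum_{r\ge1}2^{-Kr}<1$.
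\end{proof}

Fix such a choice. The $k$ blocks of $P_j$ are the copies of $C_j$ in the cells that $j$ uses. We now lower the value of every set $P_j\setminus T_j$ to $b$. The formula is that of Balcan and Harvey~\cite{BH}, except that the sum of the cell valuations takes the place of cardinality.

We use the following theorem of Edmonds~\cite{Edmonds}. If $f_0$ is an integer-valued submodular valuation, then the sets $X$ such that $|Y|\le f_0(Y)$ for all $Y\subseteq X$ are the independent sets of a matroid. The rank function of this matroid is at most $f_0$.

\begin{lemma}\label{lem:matroid}
For every marking $(T_1,\dots,T_J)$, there is a matroid on $E$ that satisfies Conditions~\ref{cond:low} and~\ref{cond:high}.
\end{lemma}

\begin{proof}
Let $F_j=P_j\setminus T_j$, and let $F_I=\bigcup_{j\in I}F_j$. For each cell $\gamma$, apply Lemma~\ref{lem:cell} to the sets $F_j\cap\gamma$, where $j$ ranges over the indices that use $\gamma$. Its hypothesis holds by Lemma~\ref{lem:code}. Call the resulting valuation $u_\gamma$, and define
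\begin{align*}
R(X)&=\sum_\gamma u_\gamma(X\cap\gamma),\\
\Psi(X,I)&=R(X\cup F_I)-\sum_{j\in I}\big(R(F_j)-b\big),\\
f_0(X)&=\min\Big(k,\ \min_{|I|\le2\alpha}\Psi(X,I)\Big).
\end{align*}
The function $R$ is a submodular valuation.

We first bound $\Psi$ from below. Suppose that a cell $\gamma$ is used by $r\ge1$ members of $I$. Since $u_\gamma$ is monotone and at most $2DL$, we have $u_\gamma(F_I\cap\gamma)\ge\sum_{j\in I}u_\gamma(F_j\cap\gamma)-2DL(r-1)$. Summing over cells and using Lemma~\ref{lem:expand}, we get
\begin{equation}\label{eq:psi}
\Psi(X,I)\ge\Psi(\emptyset,I)\ge b|I|-2DL\cdot\col(I)\ge b|I|/2\qquad\text{whenever }|I|\le4\alpha .
\end{equation}
Also $\Psi(\emptyset,\emptyset)=0$. Thus $f_0$ is nonnegative, monotone, and integer-valued, with $f_0(\emptyset)=0$. If $2\alpha<|I|\le4\alpha$, then \eqref{eq:psi} gives $\Psi(X,I)\ge k$. Consequently $f_0(X)\le\Psi(X,I)$ for all $I$ with $|I|\le4\alpha$.

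Next we show that $f_0$ is submodular, that is,
\[
f_0(X)+f_0(X')\ge f_0(X\cup X')+f_0(X\cap X')
\]
for all $X$ and $X'$. If $f_0(X)=k$, this holds because $f_0(X\cup X')\le k$ and $f_0(X\cap X')\le f_0(X')$. The case $f_0(X')=k$ is symmetric. Otherwise $f_0(X)=\Psi(X,I)$ and $f_0(X')=\Psi(X',I')$ for some $I$ and $I'$ of size at most $2\alpha$. The intersection of $X\cup F_I$ and $X'\cup F_{I'}$ contains $(X\cap X')\cup F_{I\cap I'}$. Since $R$ is monotone and submodular,
\[
\Psi(X,I)+\Psi(X',I')\ge\Psi(X\cup X',I\cup I')+\Psi(X\cap X',I\cap I').
\]
Both index sets on the right have size at most $4\alpha$, so the right side is at least $f_0(X\cup X')+f_0(X\cap X')$.

Let $f$ be the rank function of the matroid that Edmonds' theorem gives for $f_0$. Then $f(F_j)\le f_0(F_j)\le\Psi(F_j,\{j\})=b$, so Condition~\ref{cond:low} holds.

For Condition~\ref{cond:high}, let $Y\subseteq T_j$. Since $|Y|\le k$, it suffices to show that $\Psi(Y,I)\ge|Y|$ whenever $|I|\le2\alpha$. Call a cell \emph{shared} if it is used by $j$ and by some member of $I\setminus\{j\}$. If $I=\emptyset$, no cell is shared. Otherwise, the number of shared cells is at most $\col(I\cup\{j\})\le K(|I|+1)\le2K|I|$.

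The elements of $Y$ lie in distinct cells. If $g\in Y$ lies in a cell $\gamma$ that is not shared, then $F_I\cap\gamma$ is either empty or equal to $F_j\cap\gamma$. By Lemma~\ref{lem:cell}, adding $g$ increases $u_\gamma$ by at least 1. Therefore, by~\eqref{eq:psi},
\[
\Psi(Y,I)\ \ge\ \Psi(\emptyset,I)+|Y|-2K|I|\ \ge\ |Y|+(b/2-2K)|I|\ \ge\ |Y| . \qedhere
\]
\end{proof}

All that remains is to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let
\[
K=\lceil3\log\ell\rceil,\qquad D=2\lceil\log m\rceil,\qquad\alpha=\left\lfloor\Big(\frac m{2^{16}D^2K^3}\Big)^{1/5}\right\rfloor .
\]
If $\alpha<2$, then $m/(\log^2m\log^3\ell)$ is bounded by an absolute constant. The claim then holds for small enough $c$, because every ratio is at least 1.

Suppose that $\alpha\ge2$. Since $\alpha\le m\le\ell$, we have $D\ge2\log\alpha$ and $J\ge\ell^3\ge\alpha^2\ell$. By~\eqref{eq:size}, $k$ divides $N$ and $(\alpha+1)N\le2\alpha N\le m$. In particular, $\alpha N/k\le m\le n$. Lemmas~\ref{lem:matroid} and~\ref{lem:reduction} now show that the ratio is at least $\alpha/8$, which has the required order.
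\end{proof}

If $\ell\le2^{m^\epsilon}$ for a constant $\epsilon>0$, Theorem~\ref{thm:lower} gives a ratio of $\Omega(m^{1/5-3\epsilon/5}/\log^{2/5}m)$. This exceeds $m^{1/5-\epsilon}$ for large $m$, as claimed in Section~\ref{sec:results}.

\section{Conclusion}\label{sec:conclusion}

We showed that the best ratio of a simultaneous protocol with polynomial communication is $\tilde\Theta(m^{1/5})$. This holds for matroid rank valuations, for submodular valuations, and for every class in between.

Our bounds differ by a factor of $O(\log^2m)$, and we do not know whether a deterministic referee can achieve the same exponent. It would also be interesting to know how quickly the ratio improves for these classes when a few rounds of interaction are allowed.

\end{document}
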